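\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hZ}{\widehat{\Z}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

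\begin{document}

\title{Hecke algebras of complex reflection groups and multiplicative relations between their parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, over an algebraically closed field of any characteristic, the Hecke algebra of a complex reflection group is determined up to isomorphism by the multiplicative relations between its parameters, and that only finitely many of these relations matter. In particular, the Iwahori--Hecke algebra of any finite Coxeter group depends on $q$ only through the order of $q$. In classical types this was known from the Brundan--Kleshchev isomorphism and its generalisations. We replace the generators by power series and correct them by invertible elements. The correcting elements are obtained, uniformly in the type, from the Galois action on profinite braid groups. For Weyl groups we also show that decomposition numbers depend only on the characteristic and on the multiplicative relations between chosen square roots of the parameters.
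\end{abstract}

\section{Introduction}

The Hecke algebra of a finite reflection group is a deformation of its group algebra. As long as it is split semisimple, Tits's deformation theorem shows that its isomorphism class does not vary with the parameters. The modular representation theory of finite reductive groups requires the remaining values of the parameters, for which this argument gives nothing.

For the groups $G(r,1,n)$, the dependence on the parameters was determined by Brundan and Kleshchev \cite{BK}; see also Rouquier \cite{Rou}. They identified the Hecke algebra with a cyclotomic quiver Hecke algebra, whose presentation involves the parameters only through certain multiplicative relations, such as $q^e=1$. Thus two roots of unity of the same order give isomorphic Hecke algebras of type $A$, and this proved a conjecture on decomposition numbers recorded by Mathas \cite{Mat}. Rostam \cite{Ros} treated the groups $G(r,p,n)$. Poulain d'Andecy and Walker \cite{PW1,PW2} extended the method to affine Hecke algebras of types $B$ and $D$, and deduced that the cyclotomic quotients of type $D$ see only the order of the deformation parameter.

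\vskip .2cm
These proofs rest on a large commutative subalgebra, coming from an affine Hecke algebra. Presentations of quiver Hecke type exist for completed affine Hecke algebras of other root systems \cite{Liu}. However, the finite Hecke algebras of types $F_4,E_6,E_7,E_8$ have no comparable description as cyclotomic quotients, and most complex reflection groups have no affine Hecke algebra at all. As far as we know, it has remained open whether the Hecke algebras of the exceptional groups depend only on the multiplicative relations between their parameters. The known results concern coarser invariants. Geck and M\"uller \cite{GM} computed the decomposition numbers of the exceptional Weyl groups with equal parameters, when the characteristic $\ell$ is good and $e\ell$ divides no degree of the group, $e$ being the order of $q$. Chlouveraki \cite{Ch} proved that Schur elements are products of cyclotomic polynomials in monomials, which describes the non-semisimple locus. Thiel \cite{Th} studied how blocks vary in general flat families.

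\vskip .2cm
The purpose of this paper is to settle the question for all complex reflection groups, all parameters and all characteristics. We prove (Theorem \ref{thm-main}) that \emph{over an algebraically closed field, two families of parameters satisfying the same multiplicative relations define isomorphic Hecke algebras}. Moreover, it is enough to test a finite set of relations, which depends only on the group. So the Hecke algebras of a given group fall into finitely many isomorphism classes, with a bound independent of the field. In characteristic $\ell$ they are all defined over $\F_\ell$.

For Weyl groups we prove more. The isomorphisms can be chosen to respect the labelling of the generic characters by $\Irr(W)$, which gives equalities of decomposition numbers (Theorem \ref{thm-marked}). Over finite fields and $\ell$-adic rings they commute with induction from all parabolic subalgebras (Corollary \ref{cor-parabolic}). We do not know a previous proof of the latter property even in type $A$. We also find that the Hecke algebra of a finite reductive group over $\Z_\ell$ depends only on the closed subgroup of $\Z_\ell^\times$ generated by $q$. This may be compared with the local constancy in $q$ recently established by Eteve \cite{Ete} for unipotent representations.

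\vskip .2cm
Our isomorphisms resemble in form those used in \cite{BK} and \cite[Section 4]{PW2} to eliminate $q$. One works where power series in the generators make sense, substitutes such series for the generators, and restores the remaining relations with invertible renormalisation elements. Our series is $T\mapsto T^a$, for a profinite exponent $a$. It changes the eigenvalues of a generator as required, but destroys the braid relations. In \cite{BK,PW2} the renormalisation elements are explicit series in the commuting generators, and this step has no counterpart for the exceptional groups. We obtain them instead by viewing the profinite braid group as an \'etale fundamental group. A density argument then takes us from complete local rings to arbitrary fields.

The Galois action involved is classical. Its effect on loops around a divisor is the branch cycle argument of Fried \cite{Fr}. It was studied for braid groups by Drinfeld \cite{Dr} and Ihara \cite{Ih}, and for complex braid groups by Marin \cite{Mar2}, who also examined the action of the Grothendieck--Teichm\"uller group on the Burau representation \cite{Mar1}. The idea that arithmetic symmetries force jump loci to be built from subtori comes from work on rank one local systems, by Simpson \cite{Si} and Esnault--Kerz \cite{EK} among others. What we add is the application to the isomorphism problem for Hecke algebras.

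Unlike the quiver Hecke presentations, our isomorphisms are not explicit. They do not provide a grading, and we do not determine the finite set of relations which has to be tested.

\paragraph{Notation.} The letter $k$ always denotes an algebraically closed field, of arbitrary characteristic. We write $\hZ=\prod_p\Z_p$. For an element $x$ of a profinite group and $a\in\hZ$, the power $x^a$ is defined by continuity.

\paragraph{Organisation of the paper.} Section \ref{sec-def} contains the definitions. In Section \ref{sec-aut} we construct automorphisms of the profinite braid group and compare them with parabolic subgroups. In Section \ref{sec-local} we deduce isomorphisms of Hecke algebras over complete local rings. Section \ref{sec-fields} contains the main theorem and the results on decomposition numbers.

\section{Braid groups and Hecke algebras}\label{sec-def}

\subsection{Braid groups}

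Let $V$ be a finite-dimensional complex vector space and let $W\subset\GL(V)$ be a finite group generated by reflections. Let $\cC$ be the set of $W$-orbits of reflecting hyperplanes. For $C\in\cC$, let $d_C$ be the order of the pointwise stabiliser of a hyperplane in $C$.

The quotient $V/W=\Spec\C[V]^W$ is an affine space. The hyperplanes in $C$ map onto an irreducible hypersurface, for which we fix a reduced equation $\Delta_C$. Let $X\subset V/W$ be the complement of these hypersurfaces. The braid group is $B:=\pi_1(X(\C))$, and the covering of $X$ by the regular vectors gives a surjection $B\to W$.

\begin{definition}
An \emph{arc} is a polynomial map $\gamma:\C\to V/W$ whose image meets $X$. We denote by $\beta_\gamma\in B$ the class of the loop $\theta\mapsto\gamma(\varepsilon e^{i\theta})$, for $\varepsilon>0$ small. It is defined up to conjugacy. The arc is \emph{transversal to $C$} if $\Delta_C\circ\gamma$ has a simple zero at $0$ and $\Delta_{C'}(\gamma(0))\neq0$ for all $C'\neq C$.
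\end{definition}

The elements $\beta_\gamma$ with $\gamma$ transversal to $C$ are the \emph{braid reflections of type $C$}. They form one conjugacy class of $B$, and the braid reflections of all types generate $B$ \cite[Section 2]{BMR}.

By the Riemann existence theorem \cite[XII]{SGA1}, the profinite completion $\hB$ of $B$ is the \'etale fundamental group of the scheme $X$. The algebraic closure of $\C((t))$ is $\bigcup_m\C((t^{1/m}))$, and its Galois group is topologically generated by
\[\delta\ :\ t^{1/m}\mapsto e^{2\pi i/m}\,t^{1/m}\ .\]
An arc $\gamma$ defines a morphism $\Spec\C((t))\to X$. The induced map of fundamental groups, which is defined up to conjugacy, sends $\delta$ to $\beta_\gamma$.

\subsection{Hecke algebras}

Let $\T$ be the split torus over $\Z$ with coordinates $u_{C,j}$, for $C\in\cC$ and $1\leq j\leq d_C$.

\begin{definition}
Let $R$ be a commutative ring and $u\in\T(R)$. The Hecke algebra $H_u(R)$ is the quotient of the group algebra $R[B]$ by the relations
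\begin{equation}\label{rel-H}
\prod_{j=1}^{d_C}(s-u_{C,j})=0\qquad\text{for $C\in\cC$ and $s$ a braid reflection of type $C$.}
\end{equation}
We write $T_\beta$ for the image of $\beta\in B$.
\end{definition}

If $W$ is a Coxeter group, then $B$ is its Artin group and $d_C=2$. The choice $(u_{C,1},u_{C,2})=(q_C,-1)$ gives the Iwahori--Hecke algebra, which we also denote by $H_q(R)$.

We will use the following result. It is classical for Coxeter groups. In general it was conjectured in \cite{BMR} and proved by many authors; see \cite{Eti} for the history and \cite{Ts} for the last cases.

\begin{theorem}\label{thm-free}
The generic Hecke algebra, over $\Z[u_{C,j}^{\pm1}]$, is free of rank $|W|$.
\end{theorem}

We fix a basis of the generic algebra. It specialises to a basis of every $H_u(R)$.

\begin{definition}
For $u\in\T(k)$, the group of \emph{multiplicative relations} of $u$ is the set $\Rel(u)$ of Laurent monomials $\alpha$ in the coordinates of $\T$ such that $\alpha(u)=1$.
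\end{definition}

\section{Automorphisms of the profinite braid group}\label{sec-aut}

\subsection{Semilinear symmetries}

The following lemma is close to results of Marin and Michel \cite{MM}. We give a proof because we need to keep track of the orbits of hyperplanes.

\begin{lemma}\label{lem-g}
Let $\sigma$ be a field automorphism of $\C$. There is a $\sigma$-semilinear bijection $g$ of $V$ which normalises $W$ and stabilises every $C\in\cC$.
\end{lemma}
\begin{proof}
We may assume that $W$ is irreducible, and we use the Shephard--Todd classification up to conjugacy in $\GL(V)$ \cite{LT}.

$\bullet$ If $W$ is a Weyl group, write $V=V_\Q\otimes\C$ and take $g=1\otimes\sigma$. It commutes with $W$ and fixes every reflecting hyperplane.

$\bullet$ If $W=G(r,p,n)$, let $g$ act by $\sigma$ on the standard coordinates. The coordinate hyperplanes are preserved. Let $\zeta=e^{2\pi i/r}$. The hyperplanes $x_i=\zeta^mx_j$ form one orbit, unless $n=2$ and $p$ is even, in which case there are two, given by the parity of $m$. In that case $r$ is even, so $\sigma(\zeta)$ is an odd power of $\zeta$ and the parity is preserved.

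$\bullet$ Otherwise $W$ is primitive. Let $g_0$ be any $\sigma$-semilinear bijection. Then $g_0Wg_0^{-1}$ is a primitive reflection group with the same rank, order and number of reflecting hyperplanes as $W$. These invariants distinguish the primitive groups. So we can compose $g_0$ with a linear map to get $g$ normalising $W$.

This $g$ permutes $\cC$ and preserves the sizes of the orbits. In rank at least $3$, the only remaining group with more than one orbit is $G_{26}$, where the sizes are $9$ and $12$. In rank $2$, the orbits are among the special orbits of a polyhedral group on the projective line. These have sizes $(4,4,6)$, $(6,8,12)$ or $(12,20,30)$. Both orbits of size $4$ occur only for $G_5$ and $G_7$. These two groups are normalised by the binary octahedral group, which exchanges the two orbits of size $4$. Composing $g$ with such an element if necessary completes the proof.
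\end{proof}

Let $a\in\hZ^\times$. We fix an automorphism $\sigma$ of $\C$ such that $\sigma(\zeta)=\zeta^a$ for all roots of unity $\zeta$. We also fix $g$ as in the lemma, with $g=1\otimes\sigma$ when $W$ is a Weyl group.

The formula ${}^gf:=\sigma\circ f\circ g^{-1}$ defines a $\sigma$-semilinear ring automorphism of $\C[V]^W$, which sends each $\Delta_C$ to a non-zero multiple of itself. Let $\sigma$ act on series in $t$ through their coefficients. For an arc $\gamma$, define the arc ${}^g\gamma$ by
\begin{equation}\label{def-garc}
{}^gf\circ{}^g\gamma=\sigma(f\circ\gamma)\qquad\text{for all $f\in\C[V]^W$.}
\end{equation}
If $\gamma$ is transversal to $C$, then so is ${}^g\gamma$.

\begin{proposition}\label{prop-phi}
There is a continuous automorphism $\varphi$ of $\hB$ such that, for every arc $\gamma$, the element $\varphi(\beta_\gamma)$ is conjugate to $(\beta_{{}^g\gamma})^a$. In particular, $\varphi(s)$ is conjugate to $s^a$ for every braid reflection $s$.
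\end{proposition}
\begin{proof}
Let $\Theta$ be the automorphism of the scheme $X$ whose comorphism is the inverse of $f\mapsto{}^gf$. It is not a morphism over $\C$, but the \'etale fundamental group depends only on the underlying scheme. So $\Theta$ induces an automorphism $\varphi$ of $\hB$, defined up to an inner automorphism. We fix one choice.

Let $\Theta_0$ be the automorphism of $\Spec\C((t))$ with comorphism $\sigma^{-1}$. Formula (\ref{def-garc}) says that $\Theta\circ\gamma={}^g\gamma\circ\Theta_0$. On the Galois group of $\C((t))$, the map $\Theta_0$ induces conjugation by $\sigma$. For $c\in\C$ we have
\[\sigma\delta\sigma^{-1}(c\,t^{1/m})=c\,\sigma(e^{2\pi i/m})\,t^{1/m}\ ,\]
so that $\sigma\delta\sigma^{-1}=\delta^a$. The first assertion now follows from the functoriality of the fundamental group. The second follows by taking $\gamma$ transversal to $C$, since the braid reflections of type $C$ are all conjugate.
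\end{proof}

\subsection{Parabolic subgroups of Weyl groups}

In this subsection $W$ is a Weyl group and $J$ is a set of simple reflections. Let $B_J$ be the braid group of $W_J\subset\GL(V)$, and let $\iota:\hB_J\to\hB$ be induced by the standard inclusion. Let $\varphi_J$ be the automorphism of $\hB_J$ given by Proposition \ref{prop-phi}, for the same $\sigma$.

\begin{proposition}\label{prop-parabolic}
The homomorphisms $\varphi\circ\iota$ and $\iota\circ\varphi_J$ differ by an inner automorphism of $\hB$.
\end{proposition}
\begin{proof}
Let $X_J\subset V/W_J$ be the analogue of $X$. Choose $b\in V_\Q$ in the closed fundamental chamber, with stabiliser $W_J$. The map $V/W_J\to V/W$ is \'etale at the image of $b$ and identifies the two discriminants near this point. So the two completed local rings coincide. Let $Y$ be the complement of the discriminant in the spectrum of this ring. We obtain homomorphisms
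\[p:\pi_1(Y)\to\hB\qquad\text{and}\qquad p_J:\pi_1(Y)\to\hB_J\ .\]
We claim that $p$ is conjugate to $\iota\circ p_J$ and that $p_J$ is surjective.

Let $\Omega$ be a small $W_J$-stable ball centred at $b$, and let $U$ be the complement of the discriminant in $\Omega/W_J$. Then $U$ is an open subset of both $X_J(\C)$ and $X(\C)$. The first inclusion is a homotopy equivalence, and the second induces the standard inclusion $B_J\to B$ \cite[Section 2.D]{BMR}.

Let $Z$ be a finite covering of $X$, and let $Z_J$ be the covering of $X_J$ obtained by restriction along $\iota$. They are isomorphic over $U$, functorially in $Z$. A finite covering of $U$ extends uniquely to a normal analytic space finite over $\Omega/W_J$ \cite[XII, Section 5]{SGA1}. So the normalisation of $V/W$ in $Z$ and that of $V/W_J$ in $Z_J$ are analytically isomorphic over $\Omega/W_J$. Completing, we see that $Z$ and $Z_J$ have functorially isomorphic pull-backs to $Y$. This proves the first part of the claim.

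Now take any connected finite covering of $X_J$. It remains connected over $U$, for every small $\Omega$. So the normalisation of $V/W_J$ in this covering has a single point above $b$. The completed local ring at that point is normal, hence a domain, and therefore the pull-back to $Y$ is connected. This proves that $p_J$ is surjective.

Finally, $g$ fixes $b$, so it induces an automorphism of $Y$ compatible with those of $X$ and $X_J$. Let $\varphi_Y$ be the induced automorphism of $\pi_1(Y)$. Writing $\sim$ for equality up to conjugation, we have
\[\varphi\,\iota\,p_J\sim\varphi\,p\sim p\,\varphi_Y\sim\iota\,p_J\,\varphi_Y\sim\iota\,\varphi_J\,p_J\ ,\]
and we can cancel the surjection $p_J$.
\end{proof}

\section{Isomorphisms over complete local rings}\label{sec-local}

In this section, $R$ is a complete noetherian local commutative ring with finite residue field $F$ of characteristic $\ell$. For example, $R$ may be a finite field or $\Z_\ell$. By Theorem \ref{thm-free}, the groups $R^\times$ and $H_u(R)^\times$ are profinite. Hence $\beta\mapsto T_\beta$ extends to a continuous homomorphism $\hB\to H_u(R)^\times$, for which we keep the same notation. For $a\in\hZ$, we set $u^a:=(u_{C,j}^a)$.

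\begin{theorem}\label{thm-local}
Let $u\in\T(R)$ and $a\in\hZ^\times$. There is an isomorphism of $R$-algebras
\[\Phi\ :\ H_{u^a}(R)\longrightarrow H_u(R)\ ,\qquad T_\beta\mapsto T_{\varphi(\beta)}\quad(\beta\in B)\ .\]
\end{theorem}
\begin{proof}
\textbf{Power series.} Let $s$ be a braid reflection of type $C$. For a positive integer $m$, the polynomial $z^m-u_{C,j}^m$ is divisible by $z-u_{C,j}$. So (\ref{rel-H}) gives $\prod_j(T_s^m-u_{C,j}^m)=0$ in $H_u(R)$. The positive integers are dense in $\hZ$, and by continuity
\begin{equation}\label{eq-power}
\prod_{j=1}^{d_C}\bigl(T_s^a-u_{C,j}^a\bigr)=0\ .
\end{equation}

\textbf{Renormalisation elements.} By Proposition \ref{prop-phi}, there is an invertible element $Q_s\in H_u(R)$ such that
\begin{equation}\label{eq-Q}
T_{\varphi(s)}=Q_s\,T_s^a\,Q_s^{-1}\ .
\end{equation}

\textbf{$\Phi$ is an algebra homomorphism.} The map $\beta\mapsto T_{\varphi(\beta)}$ is a group homomorphism from $B$ to $H_u(R)^\times$. By (\ref{eq-power}) and (\ref{eq-Q}), its linear extension to $R[B]$ annihilates the defining relations of $H_{u^a}(R)$.

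\textbf{$\Phi$ is bijective.} The image of $\Phi$ is an $R$-submodule of a finitely generated $R$-module, so it is closed. It contains $T_\beta$ for all $\beta$ in the dense subgroup $\varphi(B)$ of $\hB$, and therefore for all $\beta\in\hB$. Hence $\Phi$ is surjective. Both algebras are free of rank $|W|$, so $\Phi$ is an isomorphism.
\end{proof}

\begin{remark}
Formula (\ref{eq-Q}) has the same ingredients as the formulas of \cite{BK,PW2}. For $i\in F^\times$, let $[i]\in R$ be its Teichm\"uller lift, and let $e(i)\in R[T_s]$ be the idempotent lifting the projection onto the generalised $i$-eigenspace of $T_s$. If $a_\ell\in\Z_\ell$ is the $\ell$-component of $a$, then
\[T_s^a=\sum_{i\in F^\times}[i]^a\sum_{m\geq0}\binom{a_\ell}{m}\bigl([i]^{-1}T_s-1\bigr)^me(i)\ .\]

The passage from type $B$ to type $D$ by fixed points, used in \cite{PW2}, is also respected. Suppose that $W$ is of type $B$ and that the parameters of the coordinate hyperplanes are $(1,-1)$. Let $\eta$ be the involution multiplying $T_\beta$ by $\epsilon(\beta)$, where the character $\epsilon$ of $\hB$ is $-1$ on the braid reflections of that type and $1$ on the others. Since $a$ is odd, $\epsilon\circ\varphi=\epsilon$. So $\Phi$ commutes with $\eta$ and restricts to the fixed point subalgebras.\hfill$\triangle$
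\end{remark}

For a Weyl group, let $H_{q,J}(R)$ be the parabolic subalgebra of $H_q(R)$ attached to $J$. Let $R_J$ be its index representation, on which a standard generator of type $C$ acts by $q_C$.

\begin{corollary}\label{cor-parabolic}
Let $W$ be a Weyl group and $a\in\hZ^\times$. The equivalences of module categories given by $\Phi:H_{q^a}(R)\to H_q(R)$ and by $\Phi_J:H_{q^a,J}(R)\to H_{q,J}(R)$ commute, up to isomorphism, with restriction and induction. Moreover, the generalised $q$-Schur algebra
\[\End_{H_q(R)}\Bigl(\bigoplus_J\Ind_{H_{q,J}(R)}^{H_q(R)}R_J\Bigr)\]
is isomorphic to its analogue for $q^a$.
\end{corollary}
\begin{proof}
We have $(-1)^a=-1$, so Theorem \ref{thm-local} applies to these algebras. By Proposition \ref{prop-parabolic}, the restriction of $\Phi$ to $H_{q^a,J}(R)$ is $\Phi_J$ followed by conjugation by a unit of $H_q(R)$. This gives the assertion on restriction, and the one on induction follows by adjunction. By (\ref{eq-Q}), the pull-back of $R_J$ along $\Phi_J$ is the index representation for $q^a$. So the induced modules correspond.
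\end{proof}

\begin{corollary}
Let $W$ be a finite Coxeter group and let $(c_C)_{C\in\cC}$ be integers. If $x,x'\in R^\times$ generate the same closed subgroup, then the Iwahori--Hecke algebras over $R$ with parameters $(x^{c_C})$ and $(x'^{\,c_C})$ are isomorphic.
\end{corollary}
\begin{proof}
The closed subgroup is a quotient of $\hZ$, and every unit of a quotient ring of $\hZ$ lifts to $\hZ^\times$. So $x'=x^a$ for some $a\in\hZ^\times$.
\end{proof}

For $R=\Z_\ell$, this applies to the endomorphism algebra of the permutation module of a finite reductive group $G(q)$ on the cosets of a Borel subgroup. There is no condition on the type or on the prime $\ell\nmid q$.

\section{Isomorphisms over fields}\label{sec-fields}

\subsection{Multiplicative relations}

Let $\cI$ be the scheme whose $R$-points are the triples $(u,u',f)$, where $u,u'\in\T(R)$ and $f:H_{u'}(R)\to H_u(R)$ is an isomorphism of $R$-algebras. Writing $f$ in the fixed bases, we see that $\cI$ is a closed subscheme of $\T\times\T\times\GL_{|W|}$. So it is of finite type over $\Z$.

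\begin{lemma}\label{lem-powers}
Let $u\in\T(k)$. There is an integer $N\geq1$ such that $H_{u^a}(k)\cong H_u(k)$ for every positive integer $a$ prime to $N$.
\end{lemma}
\begin{proof}
Let $R_0\subset k$ be the subring generated by the $u_{C,j}^{\pm1}$. Choose a maximal ideal of $R_0$. Its residue field $F$ is finite, since $R_0$ is a finitely generated ring. Let $R$ be the completion of $R_0$ at this ideal. As $R_0$ is a noetherian domain, it embeds in $R$. We set
\begin{equation}\label{def-N}
N:=2\,|W|\,|F|\,|H_u(F)^\times|\ .
\end{equation}
The kernel of $H_u(R)^\times\to H_u(F)^\times$ is a pro-$\ell$ group, where $\ell$ is the characteristic of $F$. So every prime dividing the order of a finite continuous quotient of $H_u(R)^\times$ divides $N$.

Let $a$ be prime to $N$. Let $\hat a\in\hZ^\times$ have component $a$ at the primes dividing $N$ and component $1$ elsewhere. Then
\begin{equation}\label{eq-hat}
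h^{\hat a}=h^a\qquad\text{for all $h\in H_u(R)^\times$,}
\end{equation}
and in particular $u^{\hat a}=u^a$. Theorem \ref{thm-local} gives $H_{u^a}(R)\cong H_u(R)$.

The fibre of $\cI$ over the $R_0$-point $(u,u^a)$ is the spectrum of a finitely generated $R_0$-algebra $E$. We have just found an $R_0$-algebra homomorphism $E\to R$. Let $K_0\subset k$ be the fraction field of $R_0$. Since $R_0$ embeds in $R$, we have $R\otimes_{R_0}K_0\neq0$. Hence $E\otimes_{R_0}K_0\neq0$ and $E\otimes_{R_0}k\neq0$. By the Nullstellensatz the latter algebra has a $k$-point, which is the required isomorphism.
\end{proof}

\begin{theorem}\label{thm-main}
Let $W$ be a complex reflection group.
\begin{itemize}
\item[\rm(i)] If $u,u'\in\T(k)$ satisfy $\Rel(u)=\Rel(u')$, then the $k$-algebras $H_u(k)$ and $H_{u'}(k)$ are isomorphic.
\item[\rm(ii)] There is a finite set $\cM$ of Laurent monomials, depending only on $W$, such that for every $k$ the same conclusion holds as soon as $\Rel(u)\cap\cM=\Rel(u')\cap\cM$.
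\end{itemize}
In particular, the Hecke algebras of $W$ over $k$ form at most $2^{|\cM|}$ isomorphism classes.
\end{theorem}
\begin{proof}
(i) For $x\in\T(k)$, let $I(x)$ be the set of $y\in\T(k)$ such that $H_y(k)\cong H_x(k)$. It is the image of the fibre of $\cI$ over $x$, so it is constructible by Chevalley's theorem.

A closed subgroup of a torus is the intersection of the kernels of the characters which are trivial on it. So the groups generated by $u$ and by $u'$ have the same Zariski closure $D$. Let $D^\circ$ be its identity component. The group $D/D^\circ$ is cyclic, say of order $m$, and it is generated by each of $u$ and $u'$. Thus $u'D^\circ=u^bD^\circ$ for some $b$ prime to $m$.

Let $N$ be given by Lemma \ref{lem-powers} for $u$. We may replace $N$ by a multiple of itself divisible by $m$. We may then change $b$ modulo $m$ so that it is positive and prime to $N$. By the lemma,
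\[u^{b+Nj}\in I(u)\qquad\text{for all $j\geq0$.}\]
The closure of $\{u^{Nj}\}_{j\geq0}$ is a closed submonoid of an algebraic group, hence a subgroup. It is contained in $D^\circ$ and has finite index in $D$, so it equals $D^\circ$. Therefore $I(u)\cap u'D^\circ$ is dense in $u'D^\circ$. Being constructible, it contains a non-empty open subset of $u'D^\circ$.

The same argument, applied to the pair $(u',u')$, shows that $I(u')$ contains a non-empty open subset of $u'D^\circ$. Since $u'D^\circ$ is irreducible, $I(u)$ meets $I(u')$. This proves (i).

(ii) Let $Z$ be the image of $\cI$ in the scheme $\T\times\T$. It is constructible. By the Nullstellensatz, two $k$-points $u,u'$ give isomorphic algebras if and only if the scheme point underlying $(u,u')$ lies in $Z$.

For a monomial $\alpha$, let $E_\alpha\subset\T\times\T$ be the constructible set of points at which exactly one of $\alpha(u)-1$ and $\alpha(u')-1$ vanishes. Applying (i) to the algebraic closures of the residue fields, we see that $Z$ and the sets $E_\alpha$ cover $\T\times\T$. A noetherian scheme is quasi-compact for the constructible topology. So $Z$ and finitely many of the $E_\alpha$ already cover $\T\times\T$, and we take for $\cM$ the corresponding monomials.
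\end{proof}

\begin{corollary}
Let $W$ be a finite Coxeter group. If $q,q'\in k^\times$ have the same order, finite or infinite, then the Iwahori--Hecke algebras with equal parameters $H_q(k)$ and $H_{q'}(k)$ are isomorphic.
\end{corollary}
\begin{proof}
If the order is infinite, a relation $q^i(-1)^j=1$ forces $i=0$, and similarly for $q'$. If the order is $e<\infty$, then $(q',-1)=(q,-1)^a$ for some $a$ prime to $2e$. In both cases $(q,-1)$ and $(q',-1)$ satisfy the same relations.
\end{proof}

\begin{corollary}\label{cor-prime}
Let $W$ be a complex reflection group.
\begin{itemize}
\item[\rm(i)] If $k$ has characteristic $\ell>0$, every $H_u(k)$ is obtained by extension of scalars from an $\F_\ell$-algebra.
\item[\rm(ii)] There is an integer $\ell_0$, depending only on $W$, with the following property. For $k$ of characteristic $0$ or greater than $\ell_0$, the dimensions of the simple modules and the Cartan matrix of $H_u(k)$ depend only on the set $\Rel(u)\cap\cM$, and not on $k$.
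\end{itemize}
\end{corollary}
\begin{proof}
(i) Raising the coordinates in the fixed basis to the power $\ell$ is a semilinear ring isomorphism $H_u(k)\to H_{u^\ell}(k)$. Since $\Rel(u^\ell)=\Rel(u)$, we can compose it with a $k$-linear isomorphism $H_{u^\ell}(k)\to H_u(k)$. We get a ring automorphism $\Psi$ of $H_u(k)$, semilinear for the Frobenius map of $k$. By Lang's theorem its fixed points are an $\F_\ell$-form. (This descent argument is the one used for blocks of finite groups in \cite{Ke}.)

(ii) Fix $P\subset\cM$. By Theorem \ref{thm-main}, all $u\in\T(\C)$ with $\Rel(u)\cap\cM=P$ give the same numerical data. These data can be read from a decomposition of $1$ into primitive orthogonal idempotents. So the assertion that all such $u$ have these data is a first-order sentence about the field. Being true over $\C$, it holds over every algebraically closed field of characteristic zero or large enough. There are only finitely many $P$.
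\end{proof}

\subsection{Decomposition numbers for Weyl groups}

From now on $W$ is a Weyl group. Let $A:=\Z[v_C^{\pm1}\mid C\in\cC]$. For a family $\xi=(\xi_C)$ of units in a commutative ring $R$, we write $H(\xi,R)$ for the Iwahori--Hecke algebra with parameters $q_C=\xi_C^2$.

We recall the following facts from \cite[Chapters 7--9]{GP}. The algebra $H(v,\Q(v))$ is split semisimple. Its irreducible characters $\chi_v$ are indexed by $\chi\in\Irr(W)$. They take values in $A$ on $H(v,A)$, and setting all $v_C=1$ in $\chi_v(T_\beta)$ gives the value of $\chi$ on the image of $\beta$ in $W$.

In the representation $\chi_v$, the characteristic polynomial of a general element $\sum_wx_wT_w$ has coefficients in $A[x_w\mid w\in W]$. By specialisation we get a polynomial $P_\chi^\xi(h)$ for every $h\in H(\xi,R)$. For $R=k$, there is a unique semisimple module $S_\xi(\chi)$ having these characteristic polynomials. It lies in a single block, and every simple module occurs in some $S_\xi(\chi)$. The multiplicities of the simple modules in the $S_\xi(\chi)$ form the \emph{decomposition matrix} of $H(\xi,k)$, whose rows are indexed by $\Irr(W)$.

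\begin{definition}
An isomorphism $f:H(\xi',R)\to H(\xi,R)$ is \emph{marked} if, for all $\chi\in\Irr(W)$, we have $P^\xi_\chi(f(h))=P^{\xi'}_\chi(h)$ as polynomials in the coordinates of $h$.
\end{definition}

Marked isomorphisms are stable under composition, inversion and base change. They are parametrised by a scheme of finite type over $\Z$.

\begin{lemma}\label{lem-marked}
Let $\xi\in(k^\times)^{\cC}$. There is an integer $N\geq1$ such that, for every positive integer $a$ prime to $N$, there is a marked isomorphism $H(\xi^a,k)\to H(\xi,k)$.
\end{lemma}
\begin{proof}
Let $R_0\subset k$ be the image of $A$ under $v\mapsto\xi$. Choose a maximal ideal of $R_0$, and let $R$ be the corresponding completion. Let $\hA$ be the completion of $A$ at the preimage of this ideal. It is a regular local ring, hence a domain, which contains $A$ and maps to $R$.

We define $N$ and $\hat a$ as in the proof of Lemma \ref{lem-powers}. Formula (\ref{eq-hat}) also holds over $\hA$, which has the same residue field as $R$. Theorem \ref{thm-local}, applied with $\hat a$, gives an isomorphism
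\[\Phi\ :\ H(v^a,\hA)\longrightarrow H(v,\hA)\ .\]
It suffices to prove that $\Phi$ is marked. Indeed, base change then gives a marked isomorphism over $R$, and the last paragraph of the proof of Lemma \ref{lem-powers} gives one over $k$.

Over the fraction field of $\hA$ both algebras are split semisimple, because $v\mapsto v^a$ is injective on $A$. So for $\chi\in\Irr(W)$ we have $\chi_v\circ\Phi=\psi_{v^a}$ for some $\psi\in\Irr(W)$. We must show that $\psi=\chi$.

Let $w\in W$ have order $d$, and let $\zeta=e^{2\pi i/d}$. Choose a regular vector $x\in V$ and write $x=x_1+\dots+x_d$ with $wx_j=\zeta^jx_j$. We set
\[\tilde\gamma(t):=\sum_{j=1}^dt^{j/d}x_j\ .\]
Then $\delta\tilde\gamma=w\tilde\gamma$ and $\tilde\gamma(1)=x$. So the image $\gamma$ of $\tilde\gamma$ in $V/W$ is an arc. The loop $\beta_\gamma$ lifts to a path from a point $y\in V$ to $wy$. Since $w$ and $w^{-1}$ are conjugate in a Weyl group, the image of $\beta_\gamma$ in $W$ is conjugate to $w$.

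The arc ${}^g\gamma$ is the image of $\sum_jt^{j/d}g(x_j)$. As $g$ commutes with $w$ and $\hat a\equiv a\pmod d$, we have $w\,g(x_j)=\zeta^{aj}g(x_j)$. Let $c$ be an inverse of $a$ modulo $d$, so that $w^cg(x_j)=\zeta^jg(x_j)$. The previous paragraph shows that $\beta':=\beta_{{}^g\gamma}$ maps to a conjugate of $w^c$. Hence $\beta'^{\,a}$ maps to a conjugate of $w$.

By Proposition \ref{prop-phi} and (\ref{eq-hat}), the element $\Phi(T_{\beta_\gamma})$ is conjugate to $T_{\beta'}^{\,a}$. Therefore
\[\psi_{v^a}(T_{\beta_\gamma})=\chi_v(T_{\beta'^{\,a}})\ .\]
Here $a$ is an integer, so $\beta_\gamma$ and $\beta'^{\,a}$ both lie in the discrete group $B$. The two sides thus belong to $A$, and we may set all $v_C=1$. We get $\psi(w)=\chi(w)$. As $w$ was arbitrary, $\psi=\chi$.
\end{proof}

\begin{theorem}\label{thm-marked}
Let $W$ be a Weyl group, and let $\xi,\xi'\in(k^\times)^{\cC}$ satisfy the same multiplicative relations. Then there is a marked isomorphism $H(\xi',k)\to H(\xi,k)$. In particular, the two algebras have the same decomposition matrix, with the same labelling of the rows by $\Irr(W)$, up to the order of the columns.
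\end{theorem}
\begin{proof}
The proof of Theorem \ref{thm-main}(i) uses three facts: isomorphism is an equivalence relation, its classes are constructible, and Lemma \ref{lem-powers} holds. The same facts hold for marked isomorphism on the torus $(k^\times)^{\cC}$, the last one by Lemma \ref{lem-marked}. So the proof applies without change. A marked isomorphism pulls $S_\xi(\chi)$ back to $S_{\xi'}(\chi)$, which gives the last assertion.
\end{proof}

With equal parameters, the decomposition matrix over $k$ therefore depends only on the order of the chosen square root of $q$. We end with a refinement of Corollary \ref{cor-prime}(i).

\begin{corollary}
Let $W$ be a Weyl group and let $k$ have characteristic $\ell>0$. Every block of an Iwahori--Hecke algebra of $W$ over $k$ is obtained by extension of scalars from an $\F_\ell$-algebra.
\end{corollary}
\begin{proof}
Write the algebra as $H(\xi,k)$. Construct $\Psi$ as in the proof of Corollary \ref{cor-prime}(i), using the standard basis and a marked isomorphism $H(\xi^\ell,k)\to H(\xi,k)$. Then $P_\chi^\xi(\Psi(h))$ is obtained from $P^\xi_\chi(h)$ by raising its coefficients to the power $\ell$.

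For a block idempotent $b$, the polynomial $P^\xi_\chi(b)$ has coefficients in $\F_\ell$, and it records whether $S_\xi(\chi)$ lies in that block. So the block idempotents $b$ and $\Psi(b)$ act in the same way on every $S_\xi(\chi)$, and hence they are equal. Lang's theorem now applies to the restriction of $\Psi$ to the block.
\end{proof}

\end{document}
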